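\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cum}{Cum}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\id}{id}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\renewcommand\P{\mathbb{P}}
\renewcommand\S{\mathcal{S}}
\renewcommand\i{\mathbf{i}}
\newcommand\E{\mathbb{E}}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\M{\mathbb{M}}
\newcommand\CC{\mathcal{C}}
\newcommand\PP{\mathcal{P}}
\newcommand\B{\mathcal{B}}
\newcommand\T{\mathcal{T}}
\newcommand\1{\mathbf{1}}
\newcommand\eps{\varepsilon}

\title{Asymptotic expansion with three derivatives per genus and the optimal rate of strong convergence for polynomials in GUE matrices}
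\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X^N$ be a family of independent GUE matrices, $x$ a free semicircular system and $P$ any self-adjoint noncommutative polynomial with coefficients in $\M_D(\C)$. We prove that the expansion
$$\E\left[\frac1{DN}\Tr f(P(X^N))\right]=\sum_{g=0}^k\frac{\alpha_g^P(f)}{N^{2g}}+\mathcal O(N^{-2k-2})$$
holds as soon as $f$ is of class $\CC^{3k+3}$. Earlier results need four derivatives for each factor $N^{-2}$. Three is optimal, and was conjectured by Chen, Garza-Vargas and van Handel. We deduce that $P(X^N)$ has an eigenvalue at distance more than $\eps$ from the spectrum of $P(x)$ with probability at most $Ce^{-cN\eps^{3/2}}$, that the Hausdorff distance between the two spectra is at most $N^{-2/3+o(1)}$, and that $\E\big|\norm{P(X^N)}-\norm{P(x)}\big|=\mathcal O(N^{-2/3})$.
\end{abstract}

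\section{Introduction}

The moments of a GUE matrix of size $N$ are polynomials in $N^{-2}$ whose coefficients count maps by genus \cite{HZ}. The same holds for a polynomial $P$ in independent GUE matrices $X^N=(X_1^N,\dots,X_d^N)$, and Voiculescu \cite{Voi} identified the leading term with the help of a free semicircular system $x$. Locating individual eigenvalues calls for test functions which vanish on the spectrum of $P(x)$, hence for smooth functions in place of moments. Haagerup and Thorbj\o rnsen \cite{HT05} proved in this way that $\norm{P(X^N)}$ converges to $\norm{P(x)}$. Parraud \cite{Par} then obtained an expansion of $\E[\frac1N\Tr f(P(X^N,Z^N))]$ to every order, where $Z^N$ are deterministic matrices. His remainder after the term $N^{-2k}$ is bounded by a multiple of $N^{-2k-2}\norm{f}_{\CC^{4k+6}}$.

The number of derivatives fixes the smallest scale that such an expansion can see. Four derivatives for each factor $N^{-2}$ give the scale $N^{-1/2}$. As pointed out in \cite{Par}, three would give the scale $N^{-2/3}$ of Tracy and Widom \cite{TW}. Chen, Garza-Vargas and van Handel \cite{CGV} found another proof of the expansion, which allows matrix coefficients of very large size and gives $\norm{P(X^N)}\le\norm{P(x)}+\mathcal O_{\P}(\sqrt{\log N/N})$. It was extended to products of traces in \cite{CN}. These works also use four derivatives, and it is conjectured in \cite[Section 1.3.2]{CGV} that three suffice for every $P$.

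To our knowledge, the scale $N^{-2/3}$ has so far been reached only in special cases. The expansion with three derivatives is known for a single GUE matrix \cite{HT12}. Figalli and Guionnet \cite{FG} treated polynomials close to the identity, and Fronk, Kr\"uger and Nemish \cite{FKN} obtained the rate $N^{-2/3+o(1)}$ for the norm of quadratic polynomials. For general polynomials, the local law of \cite{EKN} and the recent universality theorem of \cite{GHW} hold in the bulk, at energies where the Dyson equation is stable. They leave out the edges and the other singular points, which are the ones that govern the expansion.

In this paper we prove the conjecture, with no assumption on $P$. We normalize GUE matrices so that their entries have variance $1/N$, and we set $\norm{f}_{\CC^s}=\sum_{l\le s}\norm{f^{(l)}}_\infty$. For a self-adjoint $P$, we denote by $\sigma_P$ the spectrum of $P(x)$ and by $\mu_P$ its distribution.

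\begin{theorem}\label{main}
Consider
\begin{itemize}
\item a family $X^N$ of $d$ independent GUE matrices of size $N$,
\item a self-adjoint polynomial $P$ of degree at most $p$ whose coefficients lie in $\M_D(\C)$ and have norm at most $c_{\max}$.
\end{itemize}
There exist linear forms $\alpha_g^P$, with $\alpha_0^P(f)=\int f\,d\mu_P$, and a constant $C$ depending only on $d,D,p,c_{\max}$, such that for all $N\ge1$, $k\ge0$ and $f:\R\to\R$ of class $\CC^{3k+3}$,
\begin{equation}\label{maineq}
\left|\E\left[\frac1{DN}\Tr f(P(X^N))\right]-\sum_{g=0}^k\frac{\alpha_g^P(f)}{N^{2g}}\right|\le\left(\frac{C(k+1)}{N}\right)^{2k+2}\norm{f}_{\CC^{3k+3}}.
\end{equation}
Moreover, $|\alpha_g^P(f)|\le(Cg)^{2g}\norm{f}_{\CC^{3g}}$ for every $g\ge1$.
\end{theorem}

Let us comment on this statement.
\begin{itemize}
\item An asymptotic expansion is unique, so for $D=1$ the coefficients are those of \cite{Par}. Besides the order of smoothness, the dependence on $k$ improves from $k^{12k}$ to $k^{2k}$, up to exponential factors.
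\item The theorem covers polynomials in $X^N$ and in deterministic matrices $Z^N=Z\otimes I_{N/D}$ with $Z\in\M_D(\C)$. Indeed, if $(H_a)$ is an orthonormal basis of the Hermitian matrices of size $D$, then $D^{-1/2}\sum_aH_a\otimes X_a^{N/D}$ is a GUE matrix of size $N$. For arbitrary $Z^N$ no such theorem can hold, by Proposition \ref{optimal} below.
\item Our constant comes from a resolution of singularities and is not explicit. Unlike the constants of \cite{CGV}, it depends on $D$.
\end{itemize}

The estimates behind Theorem \ref{main} locate the spectrum on the Tracy--Widom scale.

\begin{theorem}\label{spec}
Let $P$ be a self-adjoint polynomial with matrix coefficients.
\begin{enumerate}
\item There exist $C,c>0$, depending on $P$, such that for all $N$ and $\eps\in(0,1]$,
$$\P\Big(\sigma(P(X^N))\not\subset\sigma_P+[-\eps,\eps]\Big)\le Ce^{-cN\eps^{3/2}}.$$
\item For every $E\in\sigma_P$ there exists $C$, depending on $P$ and $E$, such that for all $N$ and $\eps\in(0,1]$,
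$$\P\Big(\dist\big(E,\sigma(P(X^N))\big)\ge\eps\Big)\le\frac{C}{N^2\eps^3}.$$
\item If $\alpha<2/3$, then almost surely the Hausdorff distance between $\sigma(P(X^N))$ and $\sigma_P$ is at most $N^{-\alpha}$ for all large $N$.
\end{enumerate}
\end{theorem}

There is no logarithmic loss in the first two points. This gives the optimal rate of strong convergence.

\begin{cor}\label{normcor}
For every polynomial $P$ with matrix coefficients there exists $C$ such that for all $N$,
$$\E\Big[\big|\norm{P(X^N)}-\norm{P(x)}\big|\Big]\le CN^{-2/3}.$$
\end{cor}

By \cite{TW}, the exponent $2/3$ cannot be improved for $P=X_1$. The next proposition shows that the factor $3$ in Theorem \ref{main} is optimal, and that the factor $4$ is optimal in the generality of \cite{Par}.

\begin{prop}\label{optimal}
Let $k,s\ge0$ be integers.
\begin{enumerate}
\item If $P=X_1$ and the left side of \eqref{maineq} is at most $CN^{-2k-2}\norm{f}_{\CC^s}$ for all $N$ and all smooth compactly supported $f$, then $s\ge3k+2$.
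\item Let $Z^N$ be a rank one projection and $P=ZX_1Z$. If the remainder in the expansion of \cite{Par} satisfies the same bound, then $s\ge4k+2$.
\end{enumerate}
\end{prop}

We do not decide whether $\CC^{3k+2}$ is enough in Theorem \ref{main}, nor whether the loss $N^{o(1)}$ in the third point of Theorem \ref{spec} can be removed.

The proof does not classify the singularities of the Dyson equation. We linearize $P$ and study the genus coefficients $F_{g,n}$ of the cumulants of $\log\det(z-P(X^N))$. We first write them as polynomials in a fixed family of algebraic functions, by the classical reduction of maps to schemes (see \cite{CMS}, and \cite{FS} for a related reduction at the spectral edge). We then bound the order of their poles by integrating along a free interpolation, in the spirit of \cite{Par} and of the method of characteristics (see e.g.\ \cite{HL}). The new observation is that after a time $t$ the linearized resolvent has norm $\mathcal O(t^{-2})$ \emph{in a suitable basis}. At distance $\kappa$ from the spectrum, each time integral is therefore confined to $t\lesssim\sqrt\kappa$. There are two such integrals per genus, and this saves one derivative. The constants obtained at this stage depend badly on $g$, and a maximum principle on semialgebraic sets repairs this. Finally we sum the genus expansion, decomposing $f$ into frequencies much as in \cite{CGV}.

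\section{Framework and preliminary results}

We write $\norm\cdot$ for the operator norm, $\norm\cdot_2$ for the Hilbert--Schmidt norm and $E_{ab}$ for the matrix units. Given a word $w=w_1\cdots w_k$ in $\{1,\dots,d\}$, we set $|w|=k$, $w'=w_2\cdots w_k$, $\bar w=w_k\cdots w_1$ and $B_w=B_{w_1}\cdots B_{w_k}$. We denote by $\PP$ the set of polynomials $P=\sum_{|w|\le p}c_w\otimes X_w$ allowed in Theorem \ref{main}, for fixed $d,D,p\ge1$ and $c_{\max}$. We fix $K\ge1$ such that $\norm{P(\sqrt t\,x)}\le K$ for all $P\in\PP$ and $t\in[0,1]$. The constants $C,c>0$ may change from line to line. They never depend on $N$.

\subsection{Free semicircular systems}

Let $(\mathcal A,\tau)$ be the von Neumann algebra generated by $x$. On $\M_m(\C)\otimes\mathcal A$ we set $\norm a_2^2=(\Tr\otimes\tau)(a^*a)$. The Wick polynomials $U_w$, defined by $U_\emptyset=1$ and
\begin{equation}\label{wick}
x_iU_w=U_{iw}+\1_{w_1=i}\,U_{w'},
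\end{equation}
form an orthonormal basis of $L^2(\mathcal A,\tau)$, and $U_w$ is orthogonal to the polynomials of degree less than $|w|$. We use two standard facts. First, for $\theta\in[0,1]$ the map $U_w\mapsto\theta^{|w|}U_w$ extends to a unital completely positive map on $\mathcal A$ \cite{BKS}. Second, the Haagerup type inequality of Bo\.zejko \cite{Boz}, applied entry by entry, states that for $a_w\in\M_m(\C)$,
\begin{equation}\label{haag}
\Big\Vert\sum_{|w|=k}a_w\otimes U_w\Big\Vert\le(k+1)\Big(\sum_{|w|=k}\norm{a_w}_2^2\Big)^{1/2}.
\end{equation}

\subsection{Pencils and linearization}

A \textbf{pencil} of size $m$ is a family $L=(Z,A_1,\dots,A_d)$ in $\M_m(\C)$, not necessarily Hermitian. We set
$$L[X]=Z\otimes1-\sum_iA_i\otimes X_i,\qquad\S(Y)=\sum_iA_iYA_i.$$
We say that $L$ is \textbf{regular at time} $t\in[0,1]$ if $L[\sqrt t\,x]$ is invertible. In that case we set
$$G=L[\sqrt t\,x]^{-1},\qquad M=(\id\otimes\tau)(G),\qquad B_i=MA_i,\qquad W_i=G\,(A_i\otimes1).$$
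Conjugating $L$ by an invertible matrix conjugates all these objects.

For a family $B=(B_1,\dots,B_d)$, let $r(B)$ be the spectral radius of the map $T_B(Y)=\sum_iB_iYB_i^*$. It is invariant under conjugation. Since $T_B$ is positive and $\Tr T_B^k(I)=\sum_{|w|=k}\norm{B_w}_2^2$, we have
\begin{equation}\label{radius}
r(B)=\lim_{k\to\infty}\Big(\sum_{|w|=k}\norm{B_w}_2^2\Big)^{1/k},\qquad r(B)^k\le\sum_{|w|=k}\norm{B_w}_2^2.
\end{equation}
Moreover, $r(B)<\rho$ if and only if $T_B(Y)<\rho Y$ for some $Y>0$; one may take $Y=\sum_k\rho^{-k}T_B^k(I)$. The next lemma is a form of the Dyson equation. Closely related statements appear in \cite{Leh,Miy}.

\begin{lemma}\label{dyson}
The pencil $L$ is regular at time $t$ if and only if there is an invertible matrix $M$ such that $Z=M^{-1}+t\S(M)$ and $t\,r(MA_1,\dots,MA_d)<1$. In that case $M=(\id\otimes\tau)(G)$ and
\begin{equation}\label{series}
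G=\sum_wt^{|w|/2}B_wM\otimes U_w.
\end{equation}
\end{lemma}

\begin{proof}
After rescaling the $A_i$ we may take $t=1$. Assume that $L$ is regular and write $G=\sum_w\gamma_w\otimes U_w$ in $L^2$, so that $\gamma_\emptyset=M$. By \eqref{wick},
$$Z\gamma_w-\1_{w\ne\emptyset}A_{w_1}\gamma_{w'}-\sum_iA_i\gamma_{iw}=\1_{w=\emptyset}I.$$
For $v\ne\emptyset$, these equations show that $L[x]\sum_u\gamma_{uv}\otimes U_u=A_{v_1}\gamma_{v'}\otimes1$. Multiplying by $G$ and taking the constant term gives $\gamma_v=MA_{v_1}\gamma_{v'}$, which is \eqref{series}. The equation for $w=\emptyset$ becomes $(Z-\S(M))M=I$, so $M$ is invertible. Then $\sum_w\norm{B_w}_2^2<\infty$, and $r(B)<1$ by \eqref{radius}.

Conversely, given $M$, the series \eqref{series} converges in norm by \eqref{haag}. Its sum is a right inverse of $L[x]$ by \eqref{wick}, hence an inverse because $\M_m(\C)\otimes\mathcal A$ is finite.
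\end{proof}

We now recall the self-adjoint linearization (see \cite{And}). Let $Q$ be the block matrix indexed by the words of length at most $p$, with $Q_{w,w}=I_D$, $Q_{iw,w}=-I_D\otimes X_i$, and zeros elsewhere. It is unitriangular and $(Q^{-1})_{w,\emptyset}=I_D\otimes X_w$. Let $u$ be the row $(c_w/2)_w$ and $v$ the column $(\1_{w=\emptyset}I_D)_w$, so that $uQ^{-1}v=P/2$. For $z\in\C$ we define the pencil $L^z$ by
$$L^z[X]=\begin{pmatrix}z&u&v^*\\u^*&0&Q^*\\v&Q&0\end{pmatrix}.$$
Its size and its matrices $A_i$ do not depend on $P\in\PP$ or on $z$, and it is Hermitian for real $z$. Gaussian elimination gives a unitriangular matrix of polynomials $V$, independent of $z$ and with coefficients bounded uniformly on $\PP$, such that
\begin{equation}\label{lin}
V^*L^zV=(z-P)\oplus\begin{pmatrix}0&I\\I&0\end{pmatrix}.
\end{equation}
Thus $L^z$ is regular at time $1$ exactly when $z\notin\sigma_P$, and then the upper left block of $G$ is $(z-P(x))^{-1}$.

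\subsection{Semialgebraic sets}\label{secsemi}

We use the Tarski--Seidenberg theorem and its usual consequences \cite{BCR}: limits, suprema and derivatives of semialgebraic functions are semialgebraic. A semialgebraic function of one variable is piecewise continuous. On each side of a point $y_0$, it either vanishes near $y_0$ or is equivalent to $c|y-y_0|^\beta$ for some $c\neq0$ and $\beta\in\mathbb Q$.

By Lemma \ref{dyson}, the set $\{(P,z):P\in\PP,\ z\notin\sigma_P\}$ is semialgebraic, and so is the matrix $M$ of $L^z$ as a function on this set. In particular $\sigma_P$ has finitely many components, and the Cauchy transform of $\mu_P$ is semialgebraic (compare \cite{SS}). The real points where this transform has no finite vertical limit form a semialgebraic null set, hence a finite set, which carries the singular part of $\mu_P$. Thus $\mu_P$ is the sum of finitely many atoms and of a measure with a semialgebraic density $\rho_P$.

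For a polynomial $\Pi$, let $\norm\Pi_1$ be the sum of the absolute values of its coefficients. The next lemma turns mere boundedness into a quantitative estimate.

\begin{lemma}\label{maxp}
Let $\Sigma\subset\R^m$ be semialgebraic. There exists $C$ such that every complex polynomial $\Pi$ of degree at most $k$ which is bounded on $\Sigma$ satisfies $\sup_\Sigma|\Pi|\le C^k\norm\Pi_1$.
\end{lemma}

\begin{proof}
Let $\iota(y)=(1,y)/\sqrt{1+|y|^2}$ and let $Y\subset\R^{m+1}$ be the closure of $\iota(\Sigma)$. It is compact and semialgebraic. We use Hironaka's theorems in the form given in \cite[Theorem 0.1 and Section 4]{BM}. First, $Y$ is the image of a compact real analytic manifold by an analytic map $\varphi=(\varphi_0,\dots,\varphi_m)$. We discard the components on which $\varphi_0$ vanishes identically; the image still contains $\iota(\Sigma)$. Second, after composing $\varphi$ with a proper surjective analytic map, we may assume that each point has local coordinates $t$ in which $\varphi_0$ is a monomial $t^a$ times a nonvanishing function.

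At each point choose a closed complex polydisc on which $\varphi$ extends holomorphically and this last factor does not vanish. The real interiors of finitely many of them cover the manifold. None of these choices depends on $\Pi$.

Let $\widetilde\Pi(u)=u_0^k\,\Pi(u_1/u_0,\dots,u_m/u_0)$. By assumption and continuity, $|\widetilde\Pi(u)|\le|u_0|^k\sup_\Sigma|\Pi|$ on $Y$. Hence in each chart $\widetilde\Pi(\varphi(t))=\mathcal O(|t^{ka}|)$ for real $t$, and so $t^{ka}$ divides the power series $\widetilde\Pi\circ\varphi$. The function $(\widetilde\Pi\circ\varphi)/\varphi_0^k$ is therefore holomorphic on the polydisc. It is bounded by its maximum on the distinguished torus, where $\varphi_0$ does not vanish. This maximum is at most $\norm\Pi_1$ times the $k$-th power of the maximum of $\max_{j\ge0}|\varphi_j/\varphi_0|$ on that torus.
\end{proof}

\subsection{GUE matrices}

Gaussian concentration gives, for all $k,N\ge1$,
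\begin{equation}\label{gue}
\E\big[\norm{X_i^N}^k\big]\le C^k\big(1+\sqrt{k/N}\big)^k.
\end{equation}
We write $\Cum_n$ for the joint cumulant of order $n$. For $g\ge0$ and $n\ge1$ we always set
$$\chi=2g-2+n.$$
Given $n$ nonempty words, draw $n$ polygons whose sides are colored by their letters. By Wick's formula (see \cite{MS}), the joint cumulant of the traces $\Tr X^N_w$ of these words is $\sum N^{-\chi}$. The sum runs over the orientable gluings of the sides in pairs which respect the colors and give a connected surface, and $g$ is the genus of that surface. Such a gluing is a map with $n$ labelled faces and a marked side in each face. If it has $e$ edges and $v$ vertices, then $\chi=e-v$.

\section{Proof of Theorem \ref{main}}

Throughout this section the constants may depend on $d$, on $n$, on the sizes of the pencils and on $\PP$. They do not depend on $g$, except in Proposition \ref{poles}.

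\subsection{A formula for the coefficients}

For a pencil $L$ with $Z$ invertible, we view $\log\det L[\sqrt tX^N]$ as the formal power series in $\sqrt t$
$$\ell(L)=N\log\det Z-\sum_{w\ne\emptyset}\frac{t^{|w|/2}}{|w|}\Tr\big((Z^{-1}A)_w\big)\Tr X^N_w.$$
The branch of $\log\det Z$ plays no role. Given pencils $L^1,\dots,L^n$, Wick's formula defines formal series $F_{g,n}$ in $t$ by
\begin{equation}\label{defF}
\Cum_n\big(\ell(L^1),\dots,\ell(L^n)\big)=\sum_{g\ge0}N^{-\chi}F_{g,n}(t;L^1,\dots,L^n).
\end{equation}
If the $L^j$ are regular at time $t$, with associated families $B^j$, we set
$$\Theta^{jl}=\sum_iB_i^j\otimes(B_i^l)^{\mathsf T},\qquad R^{jl}=\sum_{w\ne\emptyset}t^{|w|}B_w^j\otimes B_{\bar w}^l.$$
By \eqref{radius} and the Cauchy--Schwarz inequality, the spectral radius of $t\Theta^{jl}$ is at most $t\sqrt{r(B^j)r(B^l)}<1$. The series $R^{jl}$ converges, and it is the partial transpose of $t\Theta^{jl}(1-t\Theta^{jl})^{-1}$.

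\begin{lemma}\label{schemes}
As power series in $t$, we have $F_{0,2}=-\Tr\log(1-t\Theta^{12})$, and for $\chi\ge1$,
$$F_{g,n}=\Pi_{g,n}\big((R^{jl})_{j,l\le n}\big).$$
Here $\Pi_{g,n}$ is a polynomial in the matrix entries which depends only on $g$, $n$ and the sizes of the pencils. Its degree is at most $3\chi$, and $\norm{\Pi_{g,n}}_1\le(C\chi)^\chi$.
\end{lemma}

\begin{proof}
For $\chi\ge0$, the series $(-1)^nF_{g,n}$ is a sum over the edge-colored maps of genus $g$ with $n$ labelled faces and a marked side in each face. The weight of such a map is $t^e\prod_j\frac1{|w^j|}\Tr((Z^j)^{-1}A^j)_{w^j}$, where $w^j$ is the word read around face $j$.

Removing leaves as long as possible gives the core of the map. What was removed from a corner of the core is encoded by a noncrossing pairing, possibly empty. In face $j$, the sum over these pairings of the corresponding products $Z^{-1}AZ^{-1}\cdots AZ^{-1}$, with their powers of $t$, is the expansion of $M^j$. After this summation, a side of the core with color $i$ in face $j$ carries the matrix $\sqrt t\,B_i^j$.

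If $(g,n)=(0,2)$, the core is a cycle. Cycles of length $k$ contribute $\frac{t^k}k\sum_{|w|=k}\Tr B_w^1\Tr B_{\bar w}^2=\frac{t^k}k\Tr(\Theta^{12})^k$, which gives the first formula.

If $\chi\ge1$, we also erase the vertices of degree $2$ of the core. This gives a scheme, that is a map whose vertices have degree at least $3$. It has $e\le3\chi$ edges, since $2e\ge3v$ and $e-v=\chi$. Let $k_j$ be the degree of its face $j$. Counting in two ways the maps with both a marked side and a marked side of the scheme in each face, we see that we may mark sides of the scheme instead, provided that we replace $1/|w^j|$ by $1/k_j$. An edge of the scheme between faces $j$ and $l$ stands for a path colored by a nonempty word $w$. Its two sides carry $t^{|w|/2}B_w^j$ and $t^{|w|/2}B^l_{\bar w}$, so the sum over $w$ gives $R^{jl}$. Expanding the traces, we see that a marked scheme contributes at most $(\max_jm_j)^{2e}$ monomials of degree $e$ in the entries of the $R^{jl}$, where $m_j$ is the size of $L^j$. Each has the coefficient $\pm1/(k_1\cdots k_n)$.

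It remains to count marked schemes. There are at most $(6\chi)^n$ choices for the $k_j$. Once they are fixed, each scheme contributes $N^{-\chi}$ to the Wick expansion of $\E[\prod_j\Tr(X_1^N)^{k_j}]$, all of whose terms are positive. Taking $N=\chi$ in \eqref{gue}, we find at most $C^\chi\chi^{\chi+n}$ schemes.
\end{proof}

From now on, for $\chi\ge0$, we define $F_{g,n}(t;L^1,\dots,L^n)$ by these formulas whenever the pencils are regular at time $t$. It is analytic in $t$ and in the $Z^j$, including at $t=0$ because $M$ is an even function of $\sqrt t$. It is a sum of products of traces of words in the $B^j$, so it does not change if one of the pencils is conjugated.

\subsection{The order of the poles}

Let $L$ be regular at time $s$, with matrix $M$. For $t\in[0,s]$ we set
$$L(t)=\big(M^{-1}+t\S(M),A_1,\dots,A_d\big).$$
Then $L(s)=L$. By Lemma \ref{dyson}, $L(t)$ is regular at time $t$, with the same $M$ and $B$ as $L$. We denote by $\delta_{iab}$ the derivative with respect to $Z$ in the direction $-A_iE_{ab}$. Applied to $F_{g,n}$, it acts on the first pencil, while $\delta'_{iab}$ acts on the second one.

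\begin{lemma}\label{ode}
Let $L^1,\dots,L^n$ be regular at time $s$ and let $\chi\ge1$. For $t\in[0,s]$,
\begin{align}
\frac d{dt}F_{g,n}\big(t;L^1(t),\dots,L^n(t)\big)=&-\frac12\sum_j\sum_{i,a,b}\delta_{iab}\delta'_{iba}F_{g-1,n+1}(L^j,L^j,\dots)\nonumber\\
&-\frac12\sum_j\sum_{i,a,b}\sideset{}{^*}\sum\delta_{iab}F_{g_1,1+|I|}(L^j,L^I)\ \delta_{iba}F_{g_2,1+|J|}(L^j,L^J)\label{odeeq}\\
&-\sum_{j<l}\sum_{i,a,b}\delta_{iab}\delta_{iba}F_{g,n-1}(L^j\oplus L^l,\dots).\nonumber
\end{align}
The right side is evaluated at time $t$ and at the pencils $L^j(t)$. The dots stand for the remaining pencils, and $F_{-1,n+1}=0$. The starred sum runs over $g_1+g_2=g$ and $I\sqcup J=\{1,\dots,n\}\setminus\{j\}$, omitting the terms with a factor $F_{0,1}$. In the last line, $a$ and $b$ run over the indices of the first and second block respectively.
\end{lemma}

\begin{proof}
We first work with formal series. Let $\partial_{ikk'}$ be the derivative with respect to the entry $(k,k')$ of the $i$-th matrix, and set
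$$\Delta=\frac1N\sum_{i,k,k'}\partial_{ikk'}\partial_{ik'k},\qquad\langle\nabla\phi,\nabla\psi\rangle=\frac1N\sum_{i,k,k'}\partial_{ikk'}\phi\ \partial_{ik'k}\psi.$$
We have $\partial_t\E[\phi(\sqrt tX^N)]=\frac12\E[\Delta\phi(\sqrt tX^N)]$. Applying this to $\exp(\sum_jy_j\ell^j)$, where $\ell^j=\ell(L^j)$, gives
$$\partial_t\Cum_n(\ell^1,\dots,\ell^n)=\frac12\sum_j\Cum_n(\Delta\ell^j,\dots)+\sum_{j<l}\Cum_{n-1}\big(\langle\nabla\ell^j,\nabla\ell^l\rangle,\dots\big).$$
Let $W_i^N=L[\sqrt tX^N]^{-1}(A_i\otimes I_N)$, and let $\Tr_N$ and $\Tr_m$ denote the two partial traces. We have $\delta_{iab}\ell=-(\Tr_NW_i^N)_{ba}$, and differentiating $\log\det$ twice yields
\begin{align*}
\Delta\ell&=-\frac1N\sum_i\Tr\big[(\Tr_NW_i^N)^2\big]=-\frac1N\sum_{i,a,b}\delta_{iab}\ell\ \delta_{iba}\ell,\\
\langle\nabla\ell^j,\nabla\ell^l\rangle&=\frac1N\sum_i\Tr\big[\Tr_{m_j}W_i^{j,N}\ \Tr_{m_l}W_i^{l,N}\big]=-\frac1N\sum_{i,a,b}\delta_{iab}\delta_{iba}\,\ell(L^j\oplus L^l),
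\end{align*}
where in the last sum $a$ and $b$ lie in the first and second block. Next we use the identity
$$\Cum(\phi\psi,\dots)=\Cum(\phi,\psi,\dots)+\sum_{I\sqcup J}\Cum(\phi,\ell^I)\Cum(\psi,\ell^J)$$
and extract the coefficient of $N^{-\chi}$. We find that $\partial_tF_{g,n}$ is the right side of \eqref{odeeq} plus the omitted terms. Since $\delta_{iab}F_{0,1}=-(B_i)_{ba}$, the omitted terms with index $j$ add up to the derivative of $F_{g,n}$ with respect to $Z^j$ in the direction $-\sum_iA_i^jB_i^j=-\S^j(M^j)$. They cancel against the motion of $L^j(t)$.

This proves \eqref{odeeq} for small $t$, since $L^j(0)$ has an invertible constant term. Both sides are analytic on $[0,s]$, so it holds everywhere.
\end{proof}

The size of a pencil which is regular at time $t$ is measured by
$$\lambda_t(L)=\inf_{S\text{ invertible}}\ \max_i\norm{(S\otimes1)W_i(S^{-1}\otimes1)}.$$
The infimum over $S$ matters, because the two bounds of the next lemma are obtained in different bases.

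\begin{lemma}\label{smoothing}
If $L$ has size $m$ and is regular at time $s\le1$, then for $0\le t<s$,
$$\lambda_t(L(t))\le\min\left(\lambda_s(L),\ \frac{4\sqrt m}{(s-t)^2}\right).$$
\end{lemma}

\begin{proof}
By \eqref{series}, the operators attached to $L(t)$ are $W_i(t)=\sum_wt^{|w|/2}B_wB_i\otimes U_w$. So $W_i(t)$ is the image of $W_i(s)$ by the complete contraction $U_w\mapsto(t/s)^{|w|/2}U_w$, which commutes with conjugation by $S$. This gives the first bound.

Since $s\,r(B)<1$, there is $Y>0$ with $sT_B(Y)\le Y$. After conjugating by $Y^{-1/2}$ we have $sT_B(I)\le I$, hence $\sum_{|w|=k}\norm{B_w}_2^2\le ms^{-k}$. In this basis \eqref{haag} gives
$$\norm{W_i(t)}\le\sqrt{m/s}\,\sum_{k\ge0}(k+1)(t/s)^{k/2}=\frac{\sqrt{m/s}}{(1-\sqrt{t/s})^2}\le\frac{4\sqrt m}{(s-t)^2}.\qedhere$$
\end{proof}

\begin{prop}\label{poles}
Let $\chi\ge0$. There is a constant $C_g$, depending on $g,n,d$ and the sizes of the pencils, such that if $s\le1$, $\Lambda\ge2$ and $\lambda_s(L^j)\le\Lambda$ for all $j$, then
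$$|F_{g,n}(s;L^1,\dots,L^n)|\le C_g\,\Lambda^{3\chi/2}(\log\Lambda)^{\chi+1}.$$
\end{prop}

\begin{proof}
We argue by induction on $\chi$, for all sizes at once.

\textbf{Step 1: the case $\chi=0$.} Conjugate a given pencil so that $\norm{W_i}\le2\Lambda$. By \eqref{series} and \eqref{radius},
$$4dm\Lambda^2\ge\sum_i\norm{W_i}_2^2=\sum_{k\ge0}s^k\sum_{|w|=k+1}\norm{B_w}_2^2\ge\frac{r(B)}{1-s\,r(B)}.$$
Hence $1-s\,r(B)\ge c\Lambda^{-2}$. The spectral radius of $s\Theta^{12}$ is thus at most $1-c\Lambda^{-2}$, and Lemma \ref{schemes} gives $|F_{0,2}|\le C\log\Lambda$.

\textbf{Step 2: the case $\chi\ge1$.} Fix $t<s$. By Lemma \ref{smoothing}, $\lambda_t(L^j(t))\le\Lambda_t:=\min(\Lambda,C(s-t)^{-2})$, and $\Lambda_t\ge2$. The left side of \eqref{odeeq} is invariant under conjugation. So to bound it at this time $t$, we may assume that $\norm{W_i^j(t)}\le2\Lambda_t$ for all $i,j$. The same bound then holds for the direct sums $L^j(t)\oplus L^l(t)$.

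Replacing $Z$ by $Z-uA_iE_{ab}-vA_iE_{ba}$ multiplies $L[\sqrt t\,x]$ on the right by $1-W_i(uE_{ab}+vE_{ba})$. If $|u|,|v|\le1/(8\Lambda_t)$, the new pencil is therefore regular at time $t$, with $\lambda_t\le4\Lambda_t$. By Cauchy's estimate, each derivative in \eqref{odeeq} costs a factor $C\Lambda_t$ on top of the bound given by the induction hypothesis.

In the first and last lines of \eqref{odeeq}, the index $\chi$ has dropped by one. In the second line the two factors have indices $\chi_1,\chi_2\ge0$ with $\chi_1+\chi_2=\chi-1$. So the right side is at most $C_g\Lambda_t^{\beta}(\log\Lambda)^{\chi+1}$, where $\beta=2+\frac32(\chi-1)\ge2$. Finally $F_{g,n}$ vanishes at $t=0$, and
$$\int_0^s\Lambda_t^\beta\,dt\le C_g\Lambda^{\beta-1/2}=C_g\Lambda^{3\chi/2}.\qedhere$$
\end{proof}

\subsection{Uniformity in the genus}

For $P\in\PP$ and $\chi\ge0$, we set $F^P_{g,n}(z_1,\dots,z_n)=F_{g,n}(1;L^{z_1},\dots,L^{z_n})$. This function is holomorphic on $(\C\setminus\sigma_P)^n$. The next proposition is the main estimate of the paper.

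\begin{prop}\label{key}
If $P\in\PP$, $\kappa\in(0,1]$ and $\dist(z_j,\sigma_P)\ge\kappa$ for all $j$, then
\begin{equation}\label{keyeq}
|F_{g,n}^P(z_1,\dots,z_n)|\le(C\chi)^\chi\,\kappa^{-3\chi/2}\qquad\text{for all $g$ with }\chi\ge1.
\end{equation}
Moreover, $|F_{0,2}^P|\le C\log(2/\kappa)$ and $|\partial_{z_1}\partial_{z_2}F_{0,2}^P|\le C\kappa^{-2}$.
\end{prop}

\begin{proof}
By \eqref{lin} we have $\lambda_1(L^{z_j})\le C/\kappa$. Proposition \ref{poles} then gives the bound on $F_{0,2}^P$, and for $\chi\ge1$ it gives
$$\sup_{P,z}|F_{g,n}^P(z)|\le C_g\,\kappa^{-3\chi/2}\log(2/\kappa)^{\chi+1},$$
where the supremum runs over all $P$ and $z$ allowed in the statement. By Lemma \ref{schemes} and Section \ref{secsemi}, this supremum is a semialgebraic function of $\kappa$. It behaves like a power of $\kappa$ near $0$, so it is $\mathcal O(\kappa^{-3\chi/2})$, with a constant depending on $g$. In the same way, $\partial_{z_1}\partial_{z_2}F_{0,2}^P$ is semialgebraic and is $\mathcal O(\kappa^{-2}\log(2/\kappa))$ by Cauchy's estimate, hence it is $\mathcal O(\kappa^{-2})$.

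Now let $\Sigma$ be the set of the points $(\sqrt\kappa,(R^{jl})_{j,l})$, where $P,\kappa,z$ range over all the values allowed in the statement. We identify complex entries with pairs of reals. This set is semialgebraic and does not depend on $g$. We have just shown that the polynomial $(y,R)\mapsto y^{3\chi}\Pi_{g,n}(R)$ is bounded on $\Sigma$. Its degree is at most $6\chi$ and its norm $\norm\cdot_1$ is at most $(C\chi)^\chi$. Lemma \ref{maxp} yields \eqref{keyeq}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Set $\T(f)=\Tr f(P(X^N))$, and write $\Cum_n\T(f)$ for its $n$-th cumulant. For an entire function $f$, let $\alpha_{0,1}(f)=D\int f\,d\mu_P$, and for $\chi\ge0$ let
\begin{equation}\label{contour}
\alpha_{g,n}(f)=\frac{(-1)^n}{(2\pi\i)^n}\oint\cdots\oint f'(z_1)\cdots f'(z_n)\,F_{g,n}^P(z_1,\dots,z_n)\,dz_1\cdots dz_n.
\end{equation}
Any contour which winds once around $\sigma_P$ may be used.

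\begin{lemma}\label{poly}
If $f$ is a polynomial, then $\Cum_n\T(f)=\sum_gN^{-\chi}\alpha_{g,n}(f)$, and the terms with $\chi>np\deg f$ vanish.
\end{lemma}

\begin{proof}
By Wick's formula, the $n$-th cumulant of $\Tr f(P(\sqrt tX^N))$ equals $\sum_gN^{-\chi}\pi_g(t)$, where the $\pi_g$ are polynomials which vanish for $\chi>np\deg f$. For $\chi=-1$ we have $\pi_0(1)=\alpha_{0,1}(f)$ by Voiculescu's theorem.

Let $\chi\ge0$. For $|z|>K$, the pencil $L^z$ is regular at every time $t\in[0,1]$. By \eqref{lin}, the series $\ell(L^z)$ differs from $-\sum_{k\ge1}\frac1{kz^k}\Tr P(\sqrt tX^N)^k$ by $N$ times a deterministic constant, which only affects $F_{0,1}$. Take the circle $|z|=K+1$ in \eqref{contour}, and replace time $1$ by time $t$. We get an analytic function on $[0,1]$ whose Taylor series at $0$ is $\pi_g$, by \eqref{defF}. Hence its value at $1$ is $\pi_g(1)$.
\end{proof}

For $q\ge1$, let $\B_q$ be the space of entire functions of exponential type at most $q$ which are real and bounded on $\R$. Norms of such functions are taken on $\R$. The inequalities of Bernstein and of Plancherel--P\'olya \cite[Chapters 6 and 11]{Boas} state that for $f\in\B_q$,
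$$|f^{(k)}(z)|\le q^ke^{q|\Im z|}\norm f_\infty,\qquad\norm{f'(\cdot+\i\eta)}_{L^1}\le e^{q|\eta|}\norm{f'}_{L^1}.$$
We set $|f|_q=\norm f_\infty+\min(q\norm f_\infty,\norm{f'}_{L^1})$. For $0<\eta\le1$, let $\Gamma_\eta$ be the boundary of the rectangle $[-K-1,K+1]\times[-\eta,\eta]$.

\begin{prop}\label{band}
Let $P\in\PP$, $f\in\B_q$ and $\xi=q^{3/2}/N$. Then $|\alpha_{0,2}(f)|\le C|f|_q^2\log(2q)$, and for $\chi\ge1$,
\begin{equation}\label{coef}
|\alpha_{g,n}(f)|\le|f|_q^n\,(C\chi)^\chi\max(1,q/\chi)^{3\chi/2}.
\end{equation}
Moreover, for every integer $j\ge1$ such that $C\xi^2\le j\le cN$,
\begin{equation}\label{rem}
\Big|\Cum_n\T(f)-\sum_{g:\ \chi<j}N^{-\chi}\alpha_{g,n}(f)\Big|\le|f|_q^n\left[\Big(\frac{C\xi}{\sqrt j}\Big)^j+\Big(\frac{Cj}N\Big)^j\right].
\end{equation}
\end{prop}

\begin{proof}
We may assume that $|f|_q=1$. The inequalities above give $\oint_{\Gamma_\eta}|f'|\,|dz|\le Ce^{2q\eta}$. The first two bounds follow from Proposition \ref{key}, with $\eta=1/q$ and $\eta=\min(1,\chi/q)$ respectively.

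Let $C_1$ be a constant for which \eqref{keyeq} and \eqref{coef} hold, and let $c_0=1/(2eC_1)$. For $1\le\chi\le c_0N$, the sequence $(C_1\chi/N)^\chi$ is at least halved at each step. By \eqref{coef},
$$N^{-\chi}|\alpha_{g,n}(f)|\le(C_1\xi/\sqrt\chi)^\chi+(C_1\chi/N)^\chi.$$
So if $j\ge4C_1^2\xi^2$, the terms with $j\le\chi\le c_0N$ add up to at most the right side of \eqref{rem}. Since $e^{-y}\le(j/y)^j$ for $y>0$, it remains to prove that
\begin{equation}\label{trunc}
\Big|\Cum_n\T(f)-\sum_{\chi\le c_0N}N^{-\chi}\alpha_{g,n}(f)\Big|\le Ce^{-c'N}.
\end{equation}

Let $f_\nu$ be the Taylor polynomial of $f$ at $0$ of degree $\nu=\lfloor c_0N/(np)\rfloor$. By Lemma \ref{poly}, the left side of \eqref{trunc} vanishes for $f_\nu$. The assumption $C\xi^2\le j\le cN$ makes $N$ as large and $q/\nu$ as small as we wish. For real $y$ we have $|f-f_\nu|(y)\le(q|y|)^{\nu+1}/(\nu+1)!$. So by \eqref{gue},
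$$\norm{\T(f)-\T(f_\nu)}_{L^n(\P)}\le DN(Cq/\nu)^{\nu+1}\le DNe^{-\nu}.$$
As $|\T(f)|\le DN$, the two cumulants differ by at most $CN^ne^{-\nu}$. Likewise $|f-f_\nu|+|f'-f_\nu'|\le e^{-\nu}$ for $|z|\le K+2$, while $|f'|\le qe^q\le e^{\nu/(2n)}$ on $\Gamma_1$. Proposition \ref{key} with $\kappa=1$ then gives
$$\sum_{\chi\le c_0N}N^{-\chi}|\alpha_{g,n}(f)-\alpha_{g,n}(f_\nu)|\le CNe^{-\nu/2}.$$
This proves \eqref{trunc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take a Littlewood--Paley decomposition $f=\sum_qf_q$, where $q$ runs over $2,4,8,\dots$ and $f_q\in\B_q$. For every $s\ge1$,
\begin{equation}\label{LP}
\norm{f_q}_\infty\le C^sq^{-s}\norm f_{\CC^s}.
\end{equation}
The constant is geometric in $s$ because for $q>2$ one recovers $f_q$ from $f_q^{(s)}$ by $s$ convolutions with a kernel whose $L^1$ norm is $C/q$. For $g\ge1$, \eqref{coef} gives
\begin{equation}\label{coef1}
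|\alpha_{g,1}(f_q)|\le(Cg)^{2g}q^{3g-1/2}\norm{f_q}_\infty.
\end{equation}
We define $\alpha_g^P(f)=\frac1D\sum_q\alpha_{g,1}(f_q)$. By \eqref{LP} with $s=3g$, the series converges and $|\alpha_g^P(f)|\le(Cg)^{2g}\norm f_{\CC^{3g}}$. This bound already implies \eqref{maineq} when $2k+1>cN$, after enlarging $C$. So we assume that $2k+1\le cN$, and we set
$$\mathcal R_q=\frac1{DN}\Big|\E[\T(f_q)]-\sum_{g=0}^kN^{1-2g}\alpha_{g,1}(f_q)\Big|.$$
The left side of \eqref{maineq} is at most $\sum_q\mathcal R_q$. Fix a small constant $c_*$. If $q\le c_*N^{2/3}$, then \eqref{rem} applies with $n=1$ and $j=2k+1$, and gives
$$\mathcal R_q\le\big(C(k+1)/N\big)^{2k+2}\,q^{3k+5/2}\norm{f_q}_\infty.$$
If $q>c_*N^{2/3}$, we use $|\T(f_q)|\le DN\norm{f_q}_\infty$ and \eqref{coef1} to get
$$\mathcal R_q\le\big(C(k+1)\big)^{2k+2}\,(q^3/N^2)^k\norm{f_q}_\infty.$$
We now apply \eqref{LP} with $s=3k+3$. Since $\sum_qq^{-1/2}<\infty$ and $\sum_{q>c_*N^{2/3}}q^{-3}\le CN^{-2}$, we obtain \eqref{maineq}.
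\end{proof}

\section{Consequences for the spectrum}

\subsection{Proof of the first point of Theorem \ref{spec}}

Applied to $P$ itself, the expansion would lose a power of $N$ at an edge where $\mu_P$ has an atom or an unbounded density. To avoid this, we count eigenvalues through the signature of a well chosen pencil. We write $n_+$ for the number of positive eigenvalues and $\sinc y=(\sin y)/y$.

\begin{lemma}\label{count}
Let $P\in\PP$ and $\eps\in(0,1]$. Assume that $\sigma_P\cap(-\eps,\eps)=\emptyset$ and $\int y^{-2}d\mu_P(y)\le\eps^{-1/2}$. If $\omega:=N\eps^{3/2}\ge C$, then
$$\E\big|n_+(P(X^N))-DN\mu_P((0,\infty))\big|\le Ce^{-c\omega},$$
where the constants depend only on $\PP$.
\end{lemma}

\begin{proof}
Let $c_1$ be a small constant and set $j=\lfloor c_1\omega\rfloor\ge2$, $a=\eps/10$ and $q=4j/a$. We define
$$h(z)=\frac{\int_{-\infty}^z\sinc(y/a)^{2j}dy}{\int_\R\sinc(y/a)^{2j}dy},\qquad\psi=2h(1-h).$$
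Both functions lie in $\B_q$, and $|h|_q,|\psi|_q\le2$. Since $h$ increases from $0$ to $1$ and $h(0)=1/2$, we have $|h-\1_{(0,\infty)}|\le\psi$ on $\R$. Setting $\T_0(f)=\T(f)-DN\int f\,d\mu_P$, we see that the expectation in the statement is at most
\begin{equation}\label{three}
\E|\T_0(h)|+\E[\T_0(\psi)]+2DN\int\psi\,d\mu_P.
\end{equation}

The denominator of $h$ is at least $ca/\sqrt j$. If $|\Re z|\ge5a$ and $|\Im z|\le a/8$, then $|\sinc(z/a)|\le e^{1/8}a/|\Re z|$. Since $5^{-2}e^{1/4}<e^{-2}$, it follows that for such $z$,
\begin{equation}\label{decay}
|h'(z)|+|\psi'(z)|\le Ce^{-2j}\frac a{|\Re z|^2},\qquad|h(z)-\1_{\Re z>0}|+|\psi(z)|\le Ce^{-2j}\frac{a^2}{|\Re z|^2}.
\end{equation}
By the assumption on $\mu_P$, the last term of \eqref{three} is at most $C\omega e^{-2j}$.

Let $f$ be $h$ or $\psi$, and let $n\le2$. We have $\xi^2\le Cc_1^2j$ and $j\le c_1N$. So for small $c_1$ the estimate \eqref{rem} applies, and its right side is at most $Ce^{-j}$. To bound the terms with $\chi<j$, we take as contour in \eqref{contour} the boundaries of the two rectangles $\pm[5a,K+1]\times[-a/8,a/8]$. This contour stays at distance at least $a/8$ from $\sigma_P$. For $1\le\chi<j$, Proposition \ref{key} and \eqref{decay} give
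$$N^{-\chi}|\alpha_{g,n}(f)|\le Ce^{-2j}(C\chi/\omega)^\chi\le Ce^{-2j}2^{-\chi}.$$
For $\alpha_{0,2}(h)$ we integrate by parts in both variables, using the primitive $h-\1_{\Re z>0}$ of $h'$. We get $|\alpha_{0,2}(h)|\le Ca^{-2}(ae^{-2j})^2$. Hence $|\E[\T_0(h)]|$, $|\E[\T_0(\psi)]|$ and $\Var\T_0(h)$ are at most $Ce^{-j}$, which bounds \eqref{three} as claimed.
\end{proof}

We now fix $P$, and let the constants depend on it. Let $m$ be the size of $L^z$. The first step of the next proof follows the approach of \cite{DMS} to the decay of inverses of band matrices. The second one is a version of the balanced polar decomposition of \cite{AEK}.

\begin{lemma}\label{gauge}
Let $E\in\R$ be at distance $\eps\in(0,1]$ from $\sigma_P$. There is an invertible $S\in\M_m(\C)$ such that the Hermitian pencil $H=S^*L^ES$ has coefficients of norm at most $2\sqrt m$ and satisfies, for some $\eps'\in[c\eps,1]$,
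$$\sigma_H\cap(-\eps',\eps')=\emptyset,\qquad\int y^{-2}d\mu_H(y)\le\eps'^{-1/2}.$$
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $(y_0-l,y_0+l)$ be the component of $(-K-2,K+2)\setminus\sigma_P$ which contains $E$. There are finitely many components, so $l\ge c$. We have
$$\frac1{E-y}=\frac{E+y-2y_0}{(E-y_0)^2-(y-y_0)^2}.$$
Here $(y-y_0)^2\in[l^2,(2K+4)^2]$ for $y\in\sigma_P$, while $(E-y_0)^2\le l^2-l\eps$. On an interval of bounded length, the Chebyshev series of a simple pole at distance at least $c\eps$ from one end converges at the rate $e^{-ck\sqrt\eps}$. Hence $1/(E-y)$ is within $C_Ee^{-ck\sqrt\eps}$ of a polynomial of degree $k$ on $\sigma_P$.

By \eqref{lin}, $G=L^E[x]^{-1}$ is then within $C_Ee^{-ck\sqrt\eps}$ of a polynomial in $x$ of degree less than $k$. By \eqref{series}, $\sum_{|w|=k}\norm{B_wM}_2^2\le C_Ee^{-ck\sqrt\eps}$. So by \eqref{radius} we have $r(B)<1-\delta$ with $\delta=c\sqrt\eps<1$, where $c$ does not depend on $E$.

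\textbf{Step 2.} The matrices $M$ and $A_i$ are Hermitian, so $T_B(Y)=M\S(Y)M$. Choose $Y>0$ with $M\S(Y)M\le(1-\delta)Y$. This inequality is preserved if we replace $L^E$, $M$ and $Y$ by $S^*L^ES$, $S^{-1}M(S^{-1})^*$ and $S^{-1}Y(S^{-1})^*$. We choose $S$ so that $Y$ and $M$ become diagonal, with $M^2=I$.

Now $\S(Y)\le(1-\delta)Y$, so the positive map $\S$ has spectral radius at most $1-\delta$. It is self-adjoint for the Hilbert--Schmidt product, and $M$ is unitary. Therefore $\S$ and $T_B$ have norm at most $1-\delta$ for this product, and
$$\sum_{|w|=k}\norm{B_w}_2^2=\Tr T_B^k(I)\le m(1-\delta)^k.$$
In particular $\norm{A_i}_2\le\sqrt m$ and $\norm Z_2=\norm{M+\S(M)}_2\le2\sqrt m$. By \eqref{series} and \eqref{haag}, $\norm G\le4\sqrt m\,\delta^{-2}$ and $\norm G_2^2\le m/\delta$. We take $\eps'=\delta^2/(4\sqrt m)$.
\end{proof}

Let $\mathcal N(E)$ be the number of eigenvalues of $P(X^N)$ in $(-\infty,E)$. By \eqref{lin} and Sylvester's law of inertia,
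$$n_+(H[X^N])=\mathcal N(E)+N\frac{m-D}2,\qquad m\,\mu_H((0,\infty))=D\,\mu_P((-\infty,E))+\frac{m-D}2.$$
For the second identity, recall that the invertible group of a von Neumann algebra is connected. Along a path of congruences of an invertible self-adjoint element, the positive spectral projection is norm continuous and so has constant trace.

The pencils $H$ lie in a class of polynomials of degree one which does not depend on $E$. Lemma \ref{count} for this class shows that if $\dist(E,\sigma_P)=\eps$ and $N\eps^{3/2}\ge C$, then
$$\E\big|\mathcal N(E)-DN\mu_P((-\infty,E))\big|\le Ce^{-cN\eps^{3/2}}.$$
The complement of $\sigma_P+[-\eps,\eps]$ is the union of a bounded number of intervals. They carry no mass for $\mu_P$, and their finite endpoints are at distance $\eps$ from $\sigma_P$. The expected number of eigenvalues in this set is thus at most $Ce^{-cN\eps^{3/2}}$. This proves the first point of Theorem \ref{spec}, which is trivial when $N\eps^{3/2}<C$.\qed

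\subsection{Proof of the second and third points of Theorem \ref{spec}}

We first record what Proposition \ref{band} says about a bump function. Fix $\varphi\in\CC_c^\infty(\R)$ and $\gamma>0$, and set $f=\varphi((\cdot-E)/\eps)$ and $q=\eps^{-1-\gamma}$. Let $\tilde f\in\B_q$ be obtained from $f$ by a smooth Fourier cutoff at frequency $q$. Then $|\tilde f|_q\le C$, and $\Vert f-\tilde f\Vert_\infty$ is smaller than any power of $\eps$ as $\eps\to0$. We apply \eqref{rem} to $\tilde f$ with $j=1$. If $\eps\to0$, $q^{3/2}/N\to0$ and $N$ is bounded by a power of $1/\eps$, we obtain, uniformly in $E$,
\begin{equation}\label{meso}
\E[\T(f)]=DN\!\int\!f\,d\mu_P+o(1),\quad\Var\T(f)=\alpha_{0,2}(\tilde f)+o(1),\quad\Cum_n\T(f)=o(1)\ \ (n\ge3).
\end{equation}
This already constrains the limiting measure: its density never vanishes faster than a square root.

\begin{lemma}\label{mass}
For each $E\in\sigma_P$ there exist $\beta\in[0,3/2]$ and $c_E,C_E>0$ such that
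$$c_E\,y^\beta\le\mu_P([E-y,E+y])\le C_E\,y^\beta\qquad\text{for }y\in(0,1].$$
Moreover, there is $c>0$ such that $\mu_P([E-y,E+y])\ge cy^{3/2}$ for all $E\in\sigma_P$ and $y\in(0,1]$.
\end{lemma}

\begin{proof}
By Section \ref{secsemi}, on each side of a point $E$ the density either vanishes near $E$ or satisfies $\rho_P(E\pm y)\sim cy^{\beta-1}$ for some $\beta>0$. We claim that $\beta\le3/2$.

Assume that $\beta=3/2+10\gamma$ with $\gamma>0$, say on the right of $E$. Take a nonzero $\varphi\ge0$ supported in $[1,2]$. As $\eps\to0$, we have $D\int f\,d\mu_P\sim c_1\eps^\beta$ and $D\int f^2d\mu_P\sim c_2\eps^\beta$ with $c_1,c_2>0$. We apply \eqref{meso} in two different dimensions.

First let $N=\lceil\eps^{-3/2-5\gamma}\rceil$. Then $\T=\T(f)$ is nonnegative and $\E\T\to0$. By the Cauchy--Schwarz inequality,
$$(\Var\T)^2\le\E[\T]\,\E[\T^3]=\E[\T]\Big((\E\T)^3+3\,\E[\T]\Var\T+o(1)\Big).$$
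Hence $\Var\T\to0$. Therefore $\alpha_{0,2}(\tilde f)\to0$, and this quantity does not depend on $N$.

Next let $N=\lceil\theta\eps^{-\beta}\rceil$ for a fixed $\theta>0$. Now \eqref{meso} gives $\E[\T(f)^2]\to c_1^2\theta^2$ and $\E[\T(f^2)]\to c_2\theta$. But $\T(f)^2\ge\T(f^2)$, which is a contradiction for small $\theta$.

This proves the claim. The first assertion follows, with $\beta=0$ at an atom. For the second one, choose a finite set $\mathcal E$ containing the atoms, such that on each component of $\R\setminus\mathcal E$ the density is either zero, or continuous and positive. On components of the second kind, the claim gives $\rho_P\ge c\dist(\cdot,\mathcal E)^{1/2}$. It remains to note that $\sigma_P$ is the union of their closures and of the atoms.
\end{proof}

\begin{proof}[Proof of the second point]
Let $T\ge1$ be a large constant and $\kappa=\eps/T$. We define
$$\psi(y)=(T^2-u^2)\sinc^4u,\qquad u=(y-E)/\kappa.$$
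Since $u^2\sinc^4u\le\min(1,u^{-2})$ and $\beta<2$, Lemma \ref{mass} gives $\int\psi\,d\mu_P\ge(cT^2-C)\kappa^\beta$. We fix $T$ so that this is at least $\kappa^{3/2}$.

We may assume that $N\kappa^{3/2}$ is large, as otherwise there is nothing to prove. We have $\psi\in\B_q$ with $q=4/\kappa$, and $|\psi|_q\le C$. By \eqref{rem} with $j=1$, we get $|\E[\T_0(\psi)]|\le C$ and $\Var\T_0(\psi)\le|\alpha_{0,2}(\psi)|+C$. Since $\oint_{\Gamma_\kappa}|\psi|\,|dz|\le C\kappa$, an integration by parts in \eqref{contour} and Proposition \ref{key} give $|\alpha_{0,2}(\psi)|\le C$. So $\E[\T_0(\psi)^2]\le C$.

If there is no eigenvalue in $(E-\eps,E+\eps)$, then $\T(\psi)\le0$, hence $\T_0(\psi)\le-N\kappa^{3/2}$. We conclude by Markov's inequality.
\end{proof}

\begin{proof}[Proof of the third point]
We may assume that $\alpha>0$. Let $\eps=N^{-\alpha}/2$, choose $\gamma>0$ with $\frac32\alpha(1+\gamma)<1$, and choose $\1_{[-1/2,1/2]}\le\varphi\le\1_{[-1,1]}$. By \eqref{meso} and Lemma \ref{mass}, we have $\E[\T(f)]\ge cN^{1-3\alpha/2}$ for large $N$, uniformly in $E\in\sigma_P$. By \eqref{meso} and Proposition \ref{band}, the central moment of order $2n$ of $\T(f)$ is $\mathcal O((\log N)^n)$. Taking $n$ large gives $\P(\T(f)=0)=\mathcal O(N^{-3})$.

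We take a union bound over an $\eps$-net of $\sigma_P$ and apply the Borel--Cantelli lemma. Almost surely, for large $N$, every point of $\sigma_P$ is within $N^{-\alpha}$ of an eigenvalue. The other inclusion follows from the first point and the same lemma.
\end{proof}

\subsection{Proof of Corollary \ref{normcor}}

Replacing $P$ by $\left(\begin{smallmatrix}0&P\\P^*&0\end{smallmatrix}\right)$, we may assume that $P$ is self-adjoint and that both norms are the maxima of the corresponding spectra. Let $\Xi=\big|\norm{P(X^N)}-\norm{P(x)}\big|$. The first two points of Theorem \ref{spec}, with $E=\norm{P(x)}$, give $\P(\Xi>\eps)\le CN^{-2}\eps^{-3}$ for $\eps\le1$. Since $\E[\Xi^2]\le C$ by \eqref{gue},
$$\E[\Xi]\le\int_0^1\min\big(1,CN^{-2}\eps^{-3}\big)\,d\eps+C\,\P(\Xi>1)^{1/2}\le CN^{-2/3}.\eqno\qed$$

\subsection{Proof of Proposition \ref{optimal}}

Let $\varphi\ge0$ be smooth, supported in $[3,6]$ and equal to $1$ on $[4,5]$. We use the following fact from \cite[Theorem 1.1]{Par}: all the coefficients of the expansion vanish when the support of $f$ is disjoint from the spectrum of the free operator.

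For $P=X_1$, take $f(y)=\varphi(N^{2/3}(y-2))$. All the coefficients vanish. By \cite{TW}, $\E[\frac1N\Tr f(X_1^N)]\ge c/N$ for large $N$. Since $\norm f_{\CC^s}\le CN^{2s/3}$, we need $2s/3-2k-2\ge-1$, that is $s\ge3k+3/2$. As $s$ is an integer, $s\ge3k+2$.

For $P=ZX_1Z$, the only nonzero eigenvalue of $P(X^N,Z^N)$ is a centered Gaussian variable of variance $1/N$. The free operator is the compression of $x_1$ by a free projection of trace $1/N$, so its spectrum is $[-2N^{-1/2},2N^{-1/2}]$. For $f(y)=\varphi(\sqrt N\,y)$ all the coefficients vanish, the expected normalized trace equals $c/N$, and $\norm f_{\CC^s}\le CN^{s/2}$. Hence $s/2-2k-2\ge-1$, that is $s\ge4k+2$.\qed

\end{document}
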